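\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sg}{\Sigma}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\scal}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Large isoperimetric regions]{Large isoperimetric regions in manifolds with nonnegative Ricci curvature}
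\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the isoperimetric problem in a complete manifold with nonnegative Ricci curvature and Euclidean volume growth whose asymptotic cones contain no lines, apart from those of a Euclidean factor. For all large volumes outside a set of finite logarithmic measure, we show that the isoperimetric region is unique up to translations and strictly stable. No curvature decay and no regularity of the cones are assumed. This proves a conjecture and answers a question of Antonelli, Pozzetta and Semola.
\end{abstract}

\maketitle

\section{Introduction}

In what follows $M$ is a complete connected Riemannian manifold of dimension $n+1\ge2$ with $\Ric\ge0$ and \emph{Euclidean volume growth}. The latter means that
\[
\Theta=\lim_{r\to\infty}\frac{|B(x,r)|}{\omega_{n+1}r^{n+1}}>0,
\]
where $|\cdot|$ is the Riemannian volume and $\omega_{n+1}$ is the volume of the Euclidean unit ball. The \emph{isoperimetric profile} $I(v)$ is the infimum of the perimeters $P(G)$ of the sets $G\subset M$ of volume $v$. A set attaining it is an \emph{isoperimetric region}. We ask whether a region of large volume is determined by its volume, and whether its boundary is strictly stable.

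An \emph{asymptotic cone} of a manifold is a pointed Gromov--Hausdorff limit of its rescalings by factors tending to zero. Those of $M$ may be singular, and may depend on the factors. Our only further assumption is
\begin{equation}\tag{H}\label{H}
M=\rr^k\times N,\quad k\ge0,\quad\text{and no asymptotic cone of $N$ contains a line.}
\end{equation}
This is the condition under which Antonelli, Bru\`e, Fogagnolo and Pozzetta \cite{abfp} proved that isoperimetric regions of large volume exist. It always holds when the sectional curvature is nonnegative.

In cones the isoperimetric problem was solved by Morgan and Ritor\'e \cite{mr}. Ritor\'e and Vernadakis \cite{rv} approached large volumes in conically bounded convex bodies in three steps. First, the profile is asymptotic to that of the cone. Second, density estimates make the rescaled regions converge to a ball. Third, in the case of revolution, the first nonzero eigenvalue of the limit boundary is strictly larger than $n$, and this non-degeneracy gives uniqueness through the Implicit Function Theorem. Chodosh, Eichmair and Volkmann \cite{cev} obtained uniqueness in manifolds $C^{2,\alpha}$-asymptotic to a suitable smooth cone. Under \eqref{H} the first two steps are due to \cite{abfp} and \cite{apps2}.

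The closest result to ours is by Antonelli, Pozzetta and Semola \cite[Thm.~1.1]{aps}. Assuming that $M\ne\rr^{n+1}$ and that the full curvature tensor decays quadratically, they proved uniqueness and strict stability for a set of volumes of density one at infinity. They also showed that both properties can fail for arbitrarily large volumes. They conjectured that the decay assumption can be removed for surfaces \cite[Conj.~1.3]{aps}. In dimension three they asked whether strict stability persists without it when no asymptotic cone splits a line \cite[Open Question~1.4]{aps}.

We settle both problems affirmatively. Theorem~\ref{thm:main} says that \emph{under \eqref{H}, in every dimension, and for all volumes $v\ge1$ outside a set of finite measure for $dv/v$, the isoperimetric region is unique up to translations of $\rr^k$ and strictly stable modulo translations.} We follow the scheme of \cite{rv}. The difficulty lies in its third step. Without curvature bounds the rescaled boundaries need not be graphs over the limit, or over each other, and the eigenvalue gap has to be carried back from a singular cone by other means.

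Section~\ref{sec:prelim} collects the background and selects the good volumes. The selection, by the maximal function of the second derivative of $I^{(n+1)/n}$, is taken from \cite{aps}. So is the idea of integrating the Laplacian of the distance function between two regions.

In Section~\ref{sec:pert} we attach a Newtonian potential to a small perturbation of an isoperimetric region and integrate Bochner's formula on both sides of the boundary at once. The second fundamental form cancels. This gives an inequality of Nash type, Proposition~\ref{prp:nash}, and the eigenvalue gap, Proposition~\ref{prp:gap}. The computation is a variant of Reilly's formula \cite{reilly}, whose use for hypersurfaces goes back to Choi and Wang \cite{cw}. Its exterior part is in the spirit of \cite{afm}. For Poincar\'e inequalities on minimal graphs under Ricci bounds, obtained by other methods, see Ding \cite{ding}.

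Section~\ref{sec:stab} proves strict stability. In Section~\ref{sec:unique} we study the hypersurface equidistant from two isoperimetric boundaries, deduce that their symmetric difference cannot concentrate, and prove the main theorem.

\section{Preliminaries}\label{sec:prelim}

\subsection{Asymptotic cones}
We assume \eqref{H} from now on. We fix $o\in\{0\}\times N$ and call $x_1,\dots,x_k$ the coordinates of $\rr^k$. Every asymptotic cone of $M$ is a metric cone, with radial coordinate $r$ and measure $r^n\,dr\,dH^n$, over a compact $\mathrm{RCD}(n-1,n)$ space $Z$ \cite{cc,ket1}. For $n=1$ the space $Z$ is a circle of length $2\pi\Theta$.

The Laplacian of $Z$ has discrete spectrum. We write its eigenvalues as $a_j(a_j+n-1)$, with $a_j\ge0$, and call $\phi_j$ the orthonormal eigenfunctions. Harmonic functions on the cone are obtained by separation of variables \cite[\S3]{huang}. By the theorems of Lichnerowicz and Obata in this setting \cite{ket2}, $a_j\ge1$ unless $\phi_j$ is constant, and $a_j=1$ only if $r\phi_j$ is a multiple of the coordinate of an isometric factor $\rr$. So \eqref{H} provides $\gamma>0$, depending on the cone, such that
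\begin{equation}\label{eq:obata}
a_j\ge1+\gamma\quad\text{unless $\phi_j$ is constant or $r\phi_j$ is a linear function of $x_1,\dots,x_k$.}
\end{equation}

\subsection{The isoperimetric profile and isoperimetric regions}
We use the following known facts.
\begin{enumerate}
\item[(a)] The function $Y=I^{(n+1)/n}$ is concave \cite{apps1}.
\item[(b)] $I(v)\ge(n+1)(\Theta\omega_{n+1})^{1/(n+1)}v^{n/(n+1)}$, and the quotient of the two sides tends to $1$ as $v\to\infty$ \cite{brendle,abfp}.
\item[(c)] Isoperimetric regions exist for all large volumes. Given a sequence of them with volumes tending to infinity, a subsequence converges in Hausdorff distance, after translations and rescaling to unit volume, to a ball centered at a vertex of an asymptotic cone \cite[Thm.~1.2]{apps2}.
\item[(d)] An isoperimetric region $E$ can be taken open and bounded, with $\partial E$ the union of a smooth hypersurface $\Sg$ and a closed set of dimension at most $n-7$. The mean curvature of $\Sg$, i.e.\ the sum of its principal curvatures, is constant, and equals $I'(|E|)$ when this derivative exists. Every point of $\partial E$ that is nearest to some point outside $\partial E$ belongs to $\Sg$. See \cite{morgan,ritore}.
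\end{enumerate}
By (a) and (b), $Y'$ decreases to a positive limit, so $-Y''$ is a nonnegative measure which is finite on $[1/2,\infty)$. We define the scale invariant quantity
\[
\eps(v)=\sup_{0<x\le v/2}\ \frac vx\,(-Y'')\big((v-x,v+x)\big).
\]

\begin{lemma}\label{lem:good}
For every $\eps_0>0$, the set $\{v\ge1:\eps(v)>\eps_0\}$ has finite measure for $dv/v$.
\end{lemma}

\begin{proof}
By the weak type inequality for the maximal function, its intersection with $[2^j,2^{j+1}]$ has length at most $C\eps_0^{-1}2^j(-Y'')([2^{j-1},2^{j+2}])$. Divide by $2^j$ and sum over $j\ge0$.
\end{proof}

Until Theorem~\ref{thm:main} we work along a sequence of isoperimetric regions $E_i$ of volumes $v_i\to\infty$ with $\eps(v_i)\to0$. We pass to subsequences freely and usually omit the index $i$, writing $\eps=\eps(v_i)$. The profile is differentiable at $v_i$, and we rescale the metric so that this derivative is $n$. In the new metric let $V=|E|$ and $P_0=P(E)$. By (a) and (b), $V\to\Theta\omega_{n+1}$ and $P_0/V\to n+1$. We may assume that $(M,o)$ converges to an asymptotic cone. We translate $E$ so that $\int_Ex_j=0$ for all $j$.

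The constants $C$, and those implicit in $\lesssim$, depend only on $n$, $\Theta$ and the limit cone. All estimates are meant for large $i$.

For $|x|<V/2$ we have $|Y'(V+x)-Y'(V)|\lesssim\eps|x|$, with one-sided derivatives if necessary. Therefore
\begin{equation}\label{eq:profile}
I(V+x)\ge P_0\Big(1+\frac{(n+1)x}{P_0}\Big)^{n/(n+1)}-C\eps x^2,\qquad |I'(V+x)-n|\lesssim|x|.
\end{equation}
For an integrable function $h:M\to[0,1]$ of bounded variation we put
\[
\Phi(h)=|Dh|(M)-P_0-n\Big(\int h-V\Big),\qquad\Phi(G)=\Phi(\chi_G).
\]
The coarea formula gives $\Phi(h)=\int_0^1\Phi(\{h>\tau\})\,d\tau$. By \eqref{eq:profile} and $I\ge0$,
\begin{equation}\label{eq:min}
\Phi(G)\ge-C\min\{x^2,|x|\},\qquad x=|G|-V.
\end{equation}

\begin{lemma}\label{lem:density}
There is $r_0\in(0,1/4)$, depending only on $n$ and $\Theta$, with the following property. For $R\le r_0$ we have $|E\cap B(x,R)|\gtrsim R^{n+1}$ if $x\in\overline E$, and $|B(x,R)\setminus E|\gtrsim R^{n+1}$ if $x\notin E$. Moreover $P(E,B(x,R))\lesssim R^n$ for all $x$ and $R$, and
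\begin{equation}\label{eq:ball}
B(o,1-o(1))\subset E\subset B(o,1+o(1)).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:min}, $P(E)\le P(G)+C|E\triangle G|$ for every $G$ of finite volume. Let $y(R)$ be either of the two volumes in the statement. Comparison with $E\setminus B(x,R)$ or $E\cup B(x,R)$ gives $P(E,B(x,R))\le y'+Cy$ for almost every $R$. This and Bishop's inequality prove the perimeter bound. With (b) it also gives $y^{n/(n+1)}\lesssim y'+y$, and the volume bounds follow by integration.

By (c), a translate of $E$ lies in $B(o,1+o(1))$. Since $|B(o,1)|-V\to0$, the density estimate for the complement shows that this translate contains $B(o,1-o(1))$. Its barycenter in $\rr^k$ then tends to $0$, and \eqref{eq:ball} follows.
\end{proof}

\subsection{Normal geodesics}
Let $d$ be the signed distance to $\partial E$, negative in $E$. We put $\rho=1+d$ and $E_r=\{d<r\}$. For $z\in\Sg$ consider the normal geodesic $r\mapsto\exp_z(r\nu)$ on the largest closed interval where $d=r$. We call it a \emph{segment}. By (d), the pairs $(z,r)$, with $r$ interior to this interval, are smooth coordinates on an open set of full measure. A prime will denote the derivative along segments, so that $f'=\scal{\nabla f,\nabla d}$. The superscript $\top$ denotes the component orthogonal to $\nabla d$.

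The volume element is $J\,dr\,dH^n(z)$, and $J^{1/n}$ is concave in $r$ \cite{hk}. Since $\Sg$ has mean curvature $n$, we can write
\[
J=(1+r)^nj,\qquad j(z,0)=1,\qquad j\ \text{non-increasing as $r$ moves away from $0$}.
\]
We extend $j$ by zero outside the interior of the segment. On the set of pairs $(z,r)$ we define the \emph{defect measure} $e=(1+r)^n|\partial_rj|\,dH^n(z)$. It includes the jumps of $j$ at the endpoints.

Let $f(z,r)$ be bounded, supported in $|r|\le r_0$, and absolutely continuous on almost every segment except for a jump $[f]$ at $r=\tau$. If $f'$ is integrable, integration by parts in $r$ gives
\begin{equation}\label{eq:parts}
\int f'+\int_\Sg[f]\,J(z,\tau)=-n\int\frac f\rho+\int\sgn(r)f\,de.
\end{equation}
Here and below, integrals with no measure indicated are taken with respect to volume, or with respect to $H^n$ on $\Sg$.

\begin{lemma}\label{lem:defect}
After decreasing $r_0$, the following hold for $0<\tau\le r_0$, $x\in M$ and $R>0$:
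\begin{gather}
|B(x,R)\cap\{|d|\le\tau\}|\lesssim\tau R^n,\qquad|\{|d|\le\tau\}|\lesssim\tau,\label{eq:tube}\\
\int_\Sg(1-j(z,\pm\tau))\lesssim\eps\tau^2,\qquad e(\{|r|\le\tau\})\lesssim\eps\tau^2,\label{eq:defect}\\
P_0(1\pm\tau)^n\le I(|E_{\pm\tau}|)+C\eps\tau^2.\label{eq:parallel}
\end{gather}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:tube} is Bishop's inequality if $R\le\tau$. Otherwise the segments involved start in $B(x,2R)$, and we use $j\le1$ and Lemma~\ref{lem:density}. The second follows from $j\le1$.

Let $b(r)=\int_\Sg(1-j(z,r))$, which is monotone on each side of $0$. The volume of $E_r$ differs from $V+P_0((1+r)^{n+1}-1)/(n+1)$ by at most $C|r|b(r)$. So \eqref{eq:profile} gives
\[
I(|E_r|)\ge P_0(1+r)^n-C|r|b(r)-C\eps r^2.
\]
For almost every $r$, the left side is at most $P(E_r)=(1+r)^n(P_0-b(r))$. Hence $b(r)\lesssim\eps r^2$ for small $|r|$, and the remaining claims follow.
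\end{proof}

We also need a trace inequality from either side of an almost minimizing boundary.

\begin{lemma}\label{lem:trace}
Let $h:M\to[0,1]$ have bounded variation, with $|\{h\ne\chi_E\}|\le\alpha$. Let $f\in W^{1,1}(M)$ be nonnegative, bounded and continuous. Then
\[
\int f\,d|Dh|\le\int h\,(|\nabla f|+Cf)+(\Phi(h)+C\alpha^2)\sup f.
\]
The same is true with $1-h$ in place of $h$ in the first integral on the right.
\end{lemma}

\begin{proof}
Assume $\sup f=1$ and let $\tilde h=h(1-f)$. Then $|D\tilde h|\le(1-f)|Dh|+h|\nabla f|$. Let $y_\tau$ be the volume of $\{h>\tau\}\triangle\{\tilde h>\tau\}$. By \eqref{eq:min}, $\Phi(\{\tilde h>\tau\})\ge-C(\alpha^2+y_\tau)$, and so $\Phi(\tilde h)\ge-C\alpha^2-C\int hf$. The first inequality follows. For the second take $\tilde h=h+(1-h)f$.
\end{proof}

\section{Small perturbations of large isoperimetric regions}\label{sec:pert}

This section contains the two inequalities that replace the Implicit Function Theorem, Propositions~\ref{prp:nash} and~\ref{prp:gap}. They are combined in Proposition~\ref{prp:criterion}, from which both stability and uniqueness will follow.

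Let $h:M\to[0,1]$ be Lipschitz, and assume that $g=h-\chi_E$ vanishes on $\{|d|\ge t\}$ for some $t\le r_0$. The function $g$ has the sign of $d$. On each segment it has a unit jump at $r=0$, and $g'=h'$ elsewhere. We define
\[
\EE(h)=\int(|\nabla h|+h'),\qquad\Pi(h)=\int|g||d|,\qquad\mm(h)=\Big|\int g\Big|+\sum_{j=1}^k\Big|\int gx_j\Big|.
\]
If $h$ is close to the characteristic function of the region bounded by a small normal graph $\varphi$, then $\EE$ and $\Pi$ are close to $\frac12\int_\Sg|\nabla\varphi|^2$ and $\frac12\int_\Sg\varphi^2$. Formula \eqref{eq:parts} with $f=g$ yields
\begin{equation}\label{eq:calib}
\EE(h)=\Phi(h)+n\int\frac{|g||d|}\rho+\int|g|\,de.
\end{equation}

We call $h$ \emph{admissible}, of \emph{height} $t$ and \emph{size} $\alpha\le1$, if in addition
\[
|\{g\ne0\}|\le\alpha,\qquad\int h(1-h)\le\alpha^2.
\]
In this case we put $\FF=\EE+\alpha^2$. Since $\Phi(h)\ge-C\alpha^2$, \eqref{eq:calib} implies
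\begin{equation}\label{eq:crude}
\Pi+\int|g|\,de\lesssim\FF,\qquad\Phi(h)\le\EE.
\end{equation}
We shall also use the pointwise inequality
\begin{equation}\label{eq:tilt}
|\nabla^\top h|^2=|\nabla h|^2-(h')^2\le2|\nabla h|\,(|\nabla h|+h').
\end{equation}

Let $h$ be admissible. Let $\omega=\chi_{B(o,1/4)}/|B(o,1/4)|$, whose support is disjoint from that of $g$ by \eqref{eq:ball}. We put $m=\int g$ and $\tilde g=g-m\omega$. The \emph{potential} of $h$ is
\[
U=\int_0^\infty e^{\tau\Delta}\tilde g\,d\tau.
\]
Subtracting $m\omega$ makes this definition work also when $n=1$.

\begin{lemma}\label{lem:potential}
The potential is of class $C^1\cap W^{2,2}_{\mathrm{loc}}$ and satisfies $-\Delta U=\tilde g$. Outside $B(o,3)$ we have $|U|\lesssim\alpha\dist(o,\cdot)^{-n}$. Moreover, for $0<\theta\le1$,
\begin{gather}
\lambda:=\sup|\nabla U|\lesssim\alpha^{1/(n+1)},\qquad|\nabla U|\lesssim t\log\Big(2+\frac1{\max\{t,|d|\}}\Big),\label{eq:grad}\\
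D:=\int|\nabla U|^2\lesssim\theta\,\Pi+\theta^{-n}\alpha^2.\label{eq:coulomb}
\end{gather}
\end{lemma}

\begin{proof}
The heat kernel satisfies \cite{ly,jlz}
\[
p_\tau(x,y)+\sqrt\tau\,|\nabla p_\tau(x,y)|\lesssim\tau^{-(n+1)/2}\exp\big(-\dist(x,y)^2/(C\tau)\big).
\]
As $\tilde g$ has mean zero and is supported in $B(o,2)$, we obtain
\begin{equation}\label{eq:heat}
|e^{\tau\Delta}\tilde g(x)|\lesssim\alpha\,\tau^{-(n+2)/2}\exp\big(-\dist(x,B(o,2))^2/(C\tau)\big).
\end{equation}
This gives the convergence of the integral and the decay of $U$. The equation and the regularity are then standard. We also get $|\nabla U(x)|\lesssim\int|\tilde g(y)|\dist(x,y)^{-n}dy$. Splitting this integral into dyadic annuli around $x$, we deduce the first bound in \eqref{eq:grad} from Bishop's inequality and the second from \eqref{eq:tube}.

The decay of $U$ and $\nabla U$ justifies $D=\int\tilde gU=\int_0^\infty\scal{e^{\tau\Delta}\tilde g,\tilde g}\,d\tau$. By \eqref{eq:heat}, the range $\tau\ge\theta^2$ contributes at most $C\theta^{-n}\alpha^2$. For $\tau\le\theta^2$, the integrand is at most $2\scal{e^{\tau\Delta}g,g}+C\alpha^2$. By symmetry and \eqref{eq:tube},
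\[
\scal{e^{\tau\Delta}g,g}\le2\int|g(x)|\int_{\{|d(y)|\le|d(x)|\}}p_\tau(x,y)\,dy\,dx\lesssim\tau^{-1/2}\,\Pi.\qedhere
\]
\end{proof}

We remove the large part of the Hessian of $U$ by setting
\[
T=\nabla^2U+g\,\nabla d\otimes\nabla d,\qquad B=\int\big(|T|^2+\Ric(\nabla U,\nabla U)\big).
\]
Let $w=|\nabla^\top U|$. As $\nabla d$ is parallel along segments, on almost every one of them
\begin{equation}\label{eq:ode}
|U''+g|\le|T|,\qquad|w'|\le|T|.
\end{equation}

\begin{lemma}\label{lem:bochner}
We have
\begin{equation}\label{eq:bochner}
B=2\int\scal{\nabla^\top h,\nabla^\top U}-2n\int\frac{gU'}\rho+2\int|g|U'\,de+m^2\int\omega^2.
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla U$ and $\Delta U$ are in $L^2$, the integrated Bochner formula gives
\[
\int\big(|\nabla^2U|^2+\Ric(\nabla U,\nabla U)\big)=\int g^2+m^2\int\omega^2.
\]
Hence $B=2\int g^2+2\int gU''+m^2\int\omega^2$. The divergence theorem, and \eqref{eq:parts} with $f=gU'$, give respectively
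\begin{align*}
\int g^2&=-\int g\,\Delta U=\int\scal{\nabla h,\nabla U}+\int_\Sg U',\\
\int gU''&=-\int h'U'-\int_\Sg U'-n\int\frac{gU'}\rho+\int|g|U'\,de.
\end{align*}
Adding these proves the formula.
\end{proof}

The next inequality is of the type introduced by Nash \cite{nash}. Its proof also controls the trace
\[
X=\int|\nabla h||\nabla U|^2+\int_\Sg|\nabla U|^2.
\]

\begin{proposition}\label{prp:nash}
Let $h$ be admissible, of height $t$ and size $\alpha$. Then $B+X\lesssim\FF$ and, for every $0<\theta\le1$,
\begin{equation}\label{eq:nash}
\Pi(h)\lesssim\big(\theta+t+\alpha^{1/(n+1)}\big)\,\EE(h)+\theta^{-2n-1}\alpha^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $h_-=\min\{h,\chi_E\}$ and $h_+=\max\{h,\chi_E\}$. Then $|Dh_-|+|Dh_+|=|Dh|+|D\chi_E|$, so that $\Phi(h_-)+\Phi(h_+)=\Phi(h)\le\EE$. Also $h_-+(1-h_+)=1-|g|$. Apply Lemma~\ref{lem:trace} to $f=|\nabla U|^2$, in its first form with $h_-$ and in its second form with $h_+$. Since $|\nabla f|\le2|\nabla U|(|T|+|g|)$ and $(1-|g|)|g|=h(1-h)$, we get
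\begin{equation}\label{eq:X}
X\lesssim B^{1/2}D^{1/2}+D+\lambda\alpha^2+\lambda^2\FF.
\end{equation}

By \eqref{eq:ode}, on both sides of $\Sg$,
\[
\Big|U'(z,r)+\Big|\int_0^rg\Big|\Big|\le|\nabla U|(z,0)+\Big|\int_0^r|T|\Big|=:\psi(z,r).
\]
As $|g|J\lesssim1$, we have $(\int|g|J\,dr)^2\lesssim\int|g||r|J\,dr$ on each segment. Also $J(z,r)\lesssim J(z,r')$ for $r'$ between $0$ and $r$. So the Cauchy--Schwarz inequality gives $\int|g|\psi\lesssim\Pi^{1/2}(X+tB)^{1/2}$. Therefore
\begin{equation}\label{eq:gU}
\int|g|U'\le C\,\Pi^{1/2}(X+tB)^{1/2},\qquad\int|g||U'|\lesssim\Pi^{1/2}(X+tB)^{1/2}+\Pi.
\end{equation}
From \eqref{eq:bochner}, \eqref{eq:tilt}, \eqref{eq:crude} and \eqref{eq:gU} we obtain $B\lesssim\FF+X$. By \eqref{eq:coulomb} with $\theta=1$, $D\lesssim\FF$. Then \eqref{eq:X} yields $B+X\lesssim\FF$ and, used once more,
\begin{equation}\label{eq:X2}
X\lesssim D^{1/2}\FF^{1/2}+\lambda\FF.
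\end{equation}

Now test $-\Delta U=\tilde g$ with the Lipschitz function $g|d|$. As $|g|-g^2=h(1-h)$,
\[
\Pi-\alpha^2\le\int g^2|d|=\int|g|U'+\int|d|\scal{\nabla h,\nabla U}.
\]
Formula \eqref{eq:parts} with $f=d^2g$ gives $-\int d^2h'\lesssim\Pi$, and hence $\int d^2|\nabla h|\lesssim\Pi+t^2\EE$. So the last integral above is at most $C(\Pi+t^2\EE)^{1/2}X^{1/2}$. With \eqref{eq:gU} and \eqref{eq:X2} we conclude
\[
\Pi\lesssim X+t\FF+\alpha^2\lesssim D^{1/2}\FF^{1/2}+(t+\lambda)\FF+\alpha^2.
\]
Finally, \eqref{eq:coulomb} with $\theta^2$ in place of $\theta$ gives $D^{1/2}\FF^{1/2}\lesssim\theta\FF+\theta^{-2n-1}\alpha^2$. Together with \eqref{eq:grad} this proves \eqref{eq:nash}.
\end{proof}

We come to the eigenvalue gap. Only the behavior of $U$ outside $E$ has to be passed to the limit.

\begin{proposition}\label{prp:gap}
There is $c>0$, depending only on the limit cone, with the following property. If $h=h_i$ are admissible functions of heights $t=t_i\to0$ and sizes $O(t)$, and $\EE(h)=O(t^2)$, then
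\[
\EE(h)\ge(n+c)\,\Pi(h)-C\,\mm(h)^2-o(t^2).
\]
\end{proposition}

\begin{proof}
We have $B+X=O(t^2)$ and $\lambda=O(t|\log t|)$. Put $\kappa=n+1$ and $f=|\nabla U|^2$.

\emph{Step 1: reduction to the exterior of $E$.} By \eqref{eq:tilt}, \eqref{eq:bochner} and \eqref{eq:crude},
\begin{equation}\label{eq:step1}
\kappa B\le2\EE+\kappa^2\int|\nabla h|w^2-2n\kappa\int\frac{gU'}\rho+Cm^2+o(t^2).
\end{equation}
Let $\Sg'$ be the set of $z\in\Sg$ with $j(z,t)\ge1-t$ and $j(z,-t)\ge1-t$. By \eqref{eq:defect}, $H^n(\Sg\setminus\Sg')\lesssim t$. For $z\in\Sg'$ and $|r|\le t$ we have $J=1+O(t)$. On $\Sg'$ define
\[
u=\int_{-t}^tg\,dr,\qquad N_\pm=U'(z,\pm t),\qquad w_+=w(z,t),\qquad\sigma=\int_{-t}^t|T|\,dr.
\]
Then $\int_{\Sg'}\sigma^2\lesssim tB=O(t^3)$. By \eqref{eq:ode},
\[
|u-(N_--N_+)|\le\sigma,\qquad|w_+-w(z,0)|\le\sigma,\qquad\Big|2\int_{-t}^tgU'\,dr-(N_-^2-N_+^2)\Big|\le2\lambda\sigma.
\]
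The functions $u$, $N_\pm$, $w_+$ are $O(t)$ in $L^2(\Sg')$, because $|u|\le t$ and $X=O(t^2)$. It follows that
\begin{equation}\label{eq:a}
2\int\frac{gU'}\rho=\int_{\Sg'}(N_-^2-N_+^2)+o(t^2),\qquad\int_{\Sg'}u^2=\int_{\Sg'}(N_--N_+)^2+o(t^2).
\end{equation}
Next, \eqref{eq:parts} applied to $gw^2$ gives
\begin{equation}\label{eq:b}
\int|\nabla h|w^2\le\lambda^2\EE-\int h'w^2\le\lambda^2\EE+\int_\Sg w^2+2\lambda\int|g||T|+C\lambda^2\alpha\le\int_{\Sg'}w_+^2+o(t^2).
\end{equation}
On a segment starting in $\Sg'$ we have the elementary identity
\[
2\int_{-t}^tgr\,dr-u^2=2\iint_{-t<r<r'<t}(1-h(r))\,h(r')\,dr\,dr'.
\]
Its right side is at most $Ct\int h(1-h)\,dr+Ct^2\int(|\nabla h|+h')\,dr$. Hence
\begin{equation}\label{eq:c}
2\Pi\le\int_{\Sg'}u^2+o(t^2).
\end{equation}

With $\gamma$ as in \eqref{eq:obata}, define $c>0$ by $n+c=n\kappa(1+\gamma)/(\kappa+\gamma)$. By the Cauchy--Schwarz inequality,
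\[
(n+c)(N_--N_+)^2\le n\kappa N_-^2+\kappa(1+\gamma)N_+^2.
\]
We insert \eqref{eq:a}, \eqref{eq:b} and \eqref{eq:c} into \eqref{eq:step1}. As $N_+^2+w_+^2=f(z,t)$, the result is
\[
2\EE\ge2(n+c)\Pi+\kappa\Big(B-(\kappa+\gamma)\int_{\Sg'}f(z,t)\Big)-Cm^2-o(t^2).
\]
So it remains to prove
\begin{equation}\label{eq:ext}
B\ge(\kappa+\gamma)\int_{\Sg'}f(z,t)-C\,\mm(h)^2-o(t^2).
\end{equation}

\emph{Step 2: moving away from the boundary.} Fix $0<\theta<r_0/2$. Let $\eta=\eta(\rho)$ be smooth and non-decreasing, equal to $0$ for $\rho\le1+\theta$ and to $1$ for $\rho\ge1+2\theta$. Apply \eqref{eq:parts} to $(1-\eta)f\chi_{\{r>t\}}$ to get
\[
\int_\Sg f(z,t)J(z,t)\le\int\eta'f+2\int_{\{t<d<2\theta\}}|\nabla U||T|+\int_{\{t<r<2\theta\}}f\,de.
\]
By \eqref{eq:grad} and \eqref{eq:defect}, summed over dyadic values of $r$, the last term is $O(\eps t^2)$. By \eqref{eq:grad}, the preceding one is at most $C't^2\theta^{1/2}|\log\theta|$. Here $C'$ may depend on the sequence $h_i$, but not on $\theta$. Thus
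\begin{equation}\label{eq:d}
\int_{\Sg'}f(z,t)\le\int\eta'f+C't^2\theta^{1/2}|\log\theta|+o(t^2).
\end{equation}
On the support of $\eta$ the function $U$ is harmonic and $T=\nabla^2U$. Since $\nabla f\in L^1$, Bochner's formula, \eqref{eq:parts} and \eqref{eq:defect} give
\begin{equation}\label{eq:e}
B\ge\frac12\int\eta\,\Delta f=-\frac12\int\eta'f'=\frac12\int f\Big(\eta''+\frac n\rho\,\eta'\Big)-o(t^2).
\end{equation}

\emph{Step 3: the limit.} It is enough to prove \eqref{eq:ext} along a subsequence of any given subsequence. By Lemma~\ref{lem:potential} and \cite[Thm.~4.4]{ah}, we may assume that $U/t$ converges, locally uniformly and strongly in $W^{1,2}_{\mathrm{loc}}$, to a harmonic function $U_\infty=O(r^{-n})$ on the part $\{r>1\}$ of the cone. We may also assume that $\mm(h)/t$ converges. On $\{r>1\}$, the functions $\rho$ and $x_j$ converge to $r$ and $x_j$ locally uniformly, by \eqref{eq:ball}. They converge strongly in $W^{1,2}_{\mathrm{loc}}$ as well, since all their gradients have length one.

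Separation of variables and the decay give $U_\infty=\sum_{a_j\ge1}c_jr^{1-n-a_j}\phi_j$. Hence
\[
A(r):=\int_Z|\nabla U_\infty|^2(r,\cdot)=\sum_{a\ge1}A_a\,r^{-2(n+a)},\qquad A_a\ge0,\qquad A_1\lesssim\sum_{a_j=1}c_j^2.
\]
If $a_j=1$, then $r\phi_j$ is a linear function $\ell$ on $\rr^k$. Green's identity in $M$ reads
\[
\int\tilde g\,\ell=\int\scal{\nabla\eta,\,U\nabla\ell-\ell\,\nabla U}.
\]
After division by $t$, the right side tends to $(n+1)c_j$. Therefore $A_1\lesssim\lim\mm(h)^2/t^2$.

By \eqref{eq:obata}, $-\frac12rA'(r)\ge(\kappa+\gamma)A(r)-\gamma A_1$ for $r>1$. So \eqref{eq:e} implies
\[
\liminf\frac B{t^2}\ge-\frac12\int A'\eta'r^n\,dr\ge(\kappa+\gamma)\int A\eta'r^{n-1}\,dr-CA_1.
\]
On the other hand, $t^{-2}\int\eta'f\to\int A\eta'r^n\,dr$. By \eqref{eq:grad}, the last two integrals in $r$ differ by $O(\theta\log^2\theta)$. Using \eqref{eq:d} and letting $\theta\to0$ we obtain \eqref{eq:ext}.
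\end{proof}

In the next statement, $\mu_i$ will be the distribution of the heights of a perturbation, and $h_i$ its truncation at level $K$.

\begin{proposition}\label{prp:criterion}
There is no sequence of probability measures $\mu_i$ on $[0,\infty)$ with the following two properties, where $q>0$ is fixed and $S_i(K)=\int_{[0,K]}x\,d\mu_i(x)$.
\begin{enumerate}
\item[(i)] $\mu_i[0,x]\lesssim x$ and $\mu_i(x,\infty)\lesssim x^{-q}$ for all $x>0$.
\item[(ii)] For every $K\ge1$ there are $\delta_i\to0$ and admissible functions $h_i$, of height $2K\delta_i$ and size $2\delta_i$, such that
\begin{gather*}
\delta_i^{-2}\,\Pi(h_i)=S_i(K)+o(1),\qquad\delta_i^{-1}\mm(h_i)\le C\mu_i(K,\infty)+o(1),\\
\delta_i^{-2}\,\EE(h_i)\le nS_i(K)+CK\mu_i(K,\infty)+o(1).
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
By (i), a subsequence converges weakly to a probability measure $\mu$ that also satisfies (i). Let $S(K)=\int_{[0,K]}x\,d\mu$. If $K\ge1$ is not an atom of $\mu$, Proposition~\ref{prp:gap} gives
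\begin{equation}\label{eq:S1}
S(K)\lesssim K\mu(K,\infty).
\end{equation}
Then $\limsup\delta_i^{-2}\EE(h_i)\lesssim K\mu(K,\infty)$. By Proposition~\ref{prp:nash}, for every $\theta>0$ there is $C_\theta$, independent of $K$, with
\begin{equation}\label{eq:S2}
S(K)\le\theta K\mu(K,\infty)+C_\theta.
\end{equation}
By right continuity both inequalities hold for all $K\ge1$.

Fix $\Lambda$ with $\Lambda^q>2$. By (i) there are arbitrarily large $K$ with $\mu(\Lambda K,\infty)\le\frac12\mu(K,\infty)$. For such $K$, \eqref{eq:S2} with $\theta=1/(4\Lambda)$ yields
\[
\tfrac12K\mu(K,\infty)\le S(\Lambda K)\le\tfrac14K\mu(K,\infty)+C_\theta,
\]
so $S(\Lambda K)\le2C_\theta$. Hence $\int x\,d\mu<\infty$, and $K\mu(K,\infty)\to0$ as $K\to\infty$. Now \eqref{eq:S1} forces $\int x\,d\mu=0$. This contradicts $\mu(\{0\})=0$.
\end{proof}

\section{Stability of large isoperimetric regions}\label{sec:stab}

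Here we apply Proposition~\ref{prp:criterion} to infinitesimal perturbations. The \emph{index form} of $\Sg$ is
\[
Q(\varphi)=\int_\Sg\big(|\nabla\varphi|^2-W\varphi^2\big),\qquad W=\Ric(\nu,\nu)+|\mathrm{II}|^2,
\]
defined on Lipschitz functions with compact support in $\Sg$. In our normalization $W\ge n$. From now on, for a function $f$ and $s>0$, we write
\[
[f]_s=\max\{0,\min\{1,\tfrac12-f/s\}\}.
\]
This is a Lipschitz approximation of $\chi_{\{f<0\}}$ when $f$ is Lipschitz.

\begin{proposition}\label{prp:stab}
There is no sequence $\varphi=\varphi_i\in C_c^\infty(\Sg)$ with
\[
\int_\Sg|\varphi|=1,\qquad\int_\Sg\varphi=\int_\Sg\varphi x_j=0\quad(1\le j\le k),\qquad\limsup Q(\varphi)\le0.
\]
\end{proposition}

\begin{proof}
Assume there is one. The second variation formula and \eqref{eq:profile} show that the form
\[
\tilde Q(\psi)=Q(\psi)+\Big(\frac n{P_0}+C\eps\Big)\Big(\int_\Sg\psi\Big)^2
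\]
is nonnegative. So it satisfies the Cauchy--Schwarz inequality. We have $\tilde Q(\varphi)=o(1)$ and $\tilde Q(|\varphi|)\lesssim1$.

By (d) and Lemma~\ref{lem:density}, the singular set has zero capacity. For fixed $i$ there are thus cut-off functions $\chi_l\in C_c^\infty(\Sg)$, equal to $1$ on the support of $\varphi$, with $0\le\chi_l\le1$, $\chi_l\to1$ and $\int_\Sg|\nabla\chi_l|^2\to0$. Since $W\ge n$, we get $\limsup_l\tilde Q(\chi_l)\lesssim\eps$. Moreover
\[
\lim_l\tilde Q(\chi_l,|\varphi|)=-\int_\Sg(W-n)|\varphi|+O(\eps).
\]
Hence $\int_\Sg(W-n)|\varphi|=o(1)$.

Let $\mu=\mu_i$ be the probability measure with density $H^n(\{|\varphi|>x\})$. For $K\ge1$ let $\varphi_K=\max\{-K,\min\{\varphi,K\}\}$. Then $\int_\Sg\varphi_K^2=2S_i(K)$ and
\[
\int_\Sg\varphi\varphi_K=2S_i(K)+K\mu(K,\infty)\le K.
\]
The Cauchy--Schwarz inequality for $\tilde Q(\varphi,\varphi_K)$ gives
\[
\int_\Sg|\nabla\varphi_K|^2-\int_\Sg W\varphi\varphi_K\le o(1)\big(\|\nabla\varphi_K\|_{L^2}+1\big).
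\]
Therefore, with $o(1)$ independent of $K$,
\begin{equation}\label{eq:linear}
\int_\Sg|\nabla\varphi_K|^2\le2nS_i(K)+nK\mu(K,\infty)+o(1)K\lesssim K.
\end{equation}

Fix $i$ and $K$. For small $\delta$, define $h=[r-\delta\varphi_K(z)]_{\delta^3}$ in normal coordinates near the support of $\varphi$, and $h=[d]_{\delta^3}$ elsewhere. This function is admissible, of height $2K\delta$ and size $2\delta$. As $\delta\to0$,
\[
\frac{\EE(h)}{\delta^2}\to\frac12\int_\Sg|\nabla\varphi_K|^2,\qquad\frac{\Pi(h)}{\delta^2}\to S_i(K),\qquad\frac1\delta\int g\ell\to\int_\Sg\varphi_K\ell
\]
for $\ell=1,x_1,\dots,x_k$. The last integral equals $\int_\Sg(\varphi_K-\varphi)\ell$, so its modulus is at most $C\mu(K,\infty)$. By \eqref{eq:linear}, condition (ii) of Proposition~\ref{prp:criterion} holds if $\delta_i$ is chosen small enough.

Letting $\delta\to0$ in \eqref{eq:nash}, with $\theta=K^{-1/(2n+2)}$, we also get
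\[
K^2H^n(\{|\varphi|>K\})\le\int_\Sg\varphi_K^2\lesssim K^{1-1/(2n+2)}.
\]
Integration gives $\mu(K,\infty)\lesssim K^{-1/(2n+2)}$. Since $\mu[0,x]\le P_0x$, condition (i) holds too. This contradicts Proposition~\ref{prp:criterion}.
\end{proof}

\section{Uniqueness of large isoperimetric regions}\label{sec:unique}

Suppose now that, for each $i$, there is a second isoperimetric region $F$ of volume $V$, with $\int_Fx_j=0$ for all $j$, and that
\[
\delta=|E\triangle F|>0.
\]
Everything proved so far applies to $F$, with the same $P_0$ and $\Phi$. Objects attached to $F$ carry the subscript $F$. By \eqref{eq:ball}, $\delta\to0$. The density estimates of Lemma~\ref{lem:density} imply
\begin{equation}\label{eq:haus}
|d|+|d_F|\lesssim\delta^{1/(n+1)}\qquad\text{where }d\,d_F\le0.
\end{equation}
The typical distance between the two boundaries is $\delta$, which is much smaller. We have to show that little of $E\triangle F$ lies at distance much larger than $\delta$ from $\partial E$.

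We put
\[
\bar d=\tfrac12(d+d_F),\qquad\xi=d-d_F.
\]
Since both distance functions have unit gradient, almost everywhere
\begin{equation}\label{eq:orth}
\scal{\nabla\bar d,\nabla\xi}=0,\qquad\scal{\nabla\bar d,\nabla d}=|\nabla\bar d|^2=1-\tfrac14|\nabla\xi|^2.
\end{equation}

\begin{lemma}\label{lem:flux}
For every $t\ge\delta$,
\[
\int_{\{|\bar d|<\delta,\ |\xi|<t\}}|\nabla\xi|^2\lesssim\delta^2t.
\]
\end{lemma}

\begin{proof}
Let $h_1=[d]_{10\delta}$, $h_2=[d_F]_{10\delta}$ and $h=(h_1+h_2)/2$. By \eqref{eq:calib} for $E$ and for $F$, we have $\Phi(h_1)\le0$ and $\Phi(h_2)\le0$. As $|\{h\ne\chi_E\}|\lesssim\delta$, \eqref{eq:min} gives $\Phi(h)\ge-C\delta^2$. Hence
\[
\int\big(|\nabla h_1|+|\nabla h_2|-|\nabla h_1+\nabla h_2|\big)\lesssim\delta^2.
\]
The integrand is nonnegative. Where $|d|$ and $|d_F|$ are less than $5\delta$, it is at least $|\nabla\xi|^2/(40\delta)$. Thus
\begin{equation}\label{eq:low}
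\int_{\{|\bar d|\le2\delta,\ |\xi|\le5\delta\}}|\nabla\xi|^2\lesssim\delta^3.
\end{equation}

Let $0\le\psi\le1$ be Lipschitz, equal to $1$ on $[-\delta,\delta]$ and to $0$ outside $[-2\delta,2\delta]$. Let $\beta$ be the continuous function that vanishes outside $[4\delta,5\delta+t]$, equals $1$ at $5\delta$, and is affine on the two remaining intervals. The function $\zeta=\psi(\bar d)\beta(\xi)\ge0$ is supported in $\{d\ge0\ge d_F\}$. By \eqref{eq:haus} we may apply \eqref{eq:parts} to it, both for $E$ and for $F$. The two defect terms have opposite signs, and we obtain
\[
\int\scal{\nabla\zeta,\nabla\xi}\ge n\int\zeta\Big(\frac1{\rho_F}-\frac1\rho\Big)\ge0.
\]
By \eqref{eq:orth}, the derivative of $\psi$ does not contribute to the left side. So
\[
\frac1t\int_{\{5\delta<\xi<5\delta+t\}}\psi(\bar d)|\nabla\xi|^2\le\frac1\delta\int_{\{4\delta<\xi<5\delta\}}\psi(\bar d)|\nabla\xi|^2\lesssim\delta^2,
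\]
by \eqref{eq:low}. Exchanging $E$ and $F$ takes care of negative values of $\xi$.
\end{proof}

\begin{lemma}\label{lem:tail}
For every $K\ge1$,
\[
|(E\triangle F)\cap\{|d|>K\delta\}|\lesssim K^{-1/(4n+4)}\,\delta.
\]
\end{lemma}

\begin{proof}
Let $\delta\le t\lesssim\delta^{1/(n+1)}$. For $b\in(\delta/4,\delta/2)$ and $0<s\le\delta^4$ consider
\[
h=\big[\max\{d-t,\ \min\{\bar d-b,\ d+t\}\}\big]_s.
\]
The function $g=h-\chi_E$ vanishes on $\{|d|\ge2t\}$. It also vanishes outside the union of $E\triangle F$, $\{|d|\le\delta\}$ and $\{|d_F|\le\delta\}$, so that $|\{g\ne0\}|\lesssim\delta$.

The integrand of $\EE(h)$ is zero except where the function in brackets equals $\bar d-b$ and $|\bar d-b|<s/2$. There $|\xi|<6t$ and, by \eqref{eq:orth}, the integrand is
\[
\frac{|\nabla\bar d|-|\nabla\bar d|^2}s\le\frac{|\nabla\xi|^2}{4s}.
\]
By Lemma~\ref{lem:flux}, the mean value of $\EE(h)$ with respect to $b$ is at most $C\delta t$. By \eqref{eq:tube}, the mean value of $\int h(1-h)$ is at most $Cs/\delta$. So for some $b$ the function $h$ is admissible, of height $2t$ and size $C\delta$, with $\EE(h)\lesssim\delta t$.

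We apply \eqref{eq:nash} with $\theta=(\delta/t)^{1/(2n+2)}$. The restriction on $t$ gives $t+\delta^{1/(n+1)}\lesssim\theta$, and so $\Pi(h)\lesssim\theta\delta t$. Now $g=1$ on $\{t/2<d<t-s,\ \bar d\le0\}$. Letting $s\to0$ we find
\[
|\{t/2<d<t,\ \bar d\le0\}|\lesssim\delta\,(\delta/t)^{1/(2n+2)}.
\]
Taking $b\in(-\delta/2,-\delta/4)$ gives the same bound for $\{-t<d<-t/2,\ \bar d\ge0\}$. These two sets cover the part of $E\triangle F$ where $t/2<|d|<t$ and $|d|\le|d_F|$. We sum over dyadic values of $t$, recalling \eqref{eq:haus}, and then exchange $E$ and $F$. For all $t\ge\delta$ we get
\begin{equation}\label{eq:far}
|(E\triangle F)\cap\{|d|>t,\ |d_F|>t\}|\lesssim\delta\,(\delta/t)^{1/(2n+2)}.
\end{equation}

We may assume $K\ge4$. By \eqref{eq:far} with $t=\sqrt K\delta$, it remains to estimate the part of $E\triangle F$ where $|d|>K\delta$ and $|d_F|\le\sqrt K\delta$. Apply Lemma~\ref{lem:trace} for $F$, with $h=\chi_F$, in its first form to the positive part of $d$, cut off outside $B(o,3)$, and in its second form to the negative part. This gives $\int_{\Sg_F}|d|\lesssim\delta$. Hence $H^n(\Sg_F\cap\{|d|>K\delta/2\})\lesssim1/K$. The points in question lie on segments of $F$ starting in this set, within distance $\sqrt K\delta$ of it. So their volume is at most $C\delta/\sqrt K$.
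\end{proof}

\begin{proposition}\label{prp:unique}
There is no sequence of regions $F$ as above.
\end{proposition}

\begin{proof}
Let $\mu=\mu_i$ be the image of the normalized volume of $E\triangle F$ under $|d|/\delta$. By \eqref{eq:tube} and Lemma~\ref{lem:tail}, it satisfies condition (i) of Proposition~\ref{prp:criterion}. We check (ii) with $\delta_i=\delta$.

Fix $K\ge1$ and let $t=K\delta$. For small $s$ put
\[
h_0=[d_F]_s,\qquad h_1=[d+t]_s,\qquad h_2=[d-t]_s,\qquad h=\max\{h_1,\min\{h_0,h_2\}\}.
\]
Then $h$ is admissible, of height $2t$ and size $2\delta$. As $s\to0$, the function $g$ converges in $L^1$ to $(\chi_F-\chi_E)\chi_{\{|d|<t\}}$. So $\Pi(h)\to\delta^2S_i(K)$. Since $E$ and $F$ have the same volume and barycenter, $\lim_{s\to0}\mm(h)\lesssim\delta\mu(K,\infty)$.

For Lipschitz functions, the sum of the values of $\Phi$ at the maximum and at the minimum of a pair equals the sum of its values at the pair. As $h_1\le h_2$, this gives
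\[
\Phi(h)=\Phi(h_0)+\big(\Phi(h_2)-\Phi(\max\{h_0,h_2\})\big)+\big(\Phi(h_1)-\Phi(\min\{h_0,h_1\})\big).
\]
By \eqref{eq:calib} for $F$, $\Phi(h_0)\le0$. Let $\Psi(v)=I(v)-P_0-n(v-V)$. Using $j\le1$, \eqref{eq:parallel} and the lower semicontinuity of the total variation, we obtain
\[
\limsup_{s\to0}\Phi(h)\le\Psi(|E_t|)-\Psi(|F\cup E_t|)+\Psi(|E_{-t}|)-\Psi(|F\cap E_{-t}|)+C\eps t^2.
\]
The four volumes are within $Ct$ of $V$, and in this range $|\Psi'|\lesssim t$ by \eqref{eq:profile}. Also $|F\setminus E_t|+|E_{-t}\setminus F|=\delta\mu(K,\infty)$. So the right side is at most $Ct\delta\mu(K,\infty)+C\eps t^2$. Now \eqref{eq:calib} and \eqref{eq:defect} yield
\[
\limsup_{s\to0}\delta^{-2}\EE(h)\le n(1+Ct)S_i(K)+CK\mu(K,\infty)+C\eps K^2.
\]
Since $t\to0$ and $\eps\to0$, condition (ii) holds if $s=s_i$ is small enough. This contradicts Proposition~\ref{prp:criterion}.
\end{proof}

We return to the original metric and collect what has been proved.

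\begin{theorem}\label{thm:main}
Let $M=\rr^k\times N$ be a complete Riemannian manifold of dimension $n+1\ge2$, with nonnegative Ricci curvature and Euclidean volume growth. Assume that no asymptotic cone of $N$ contains a line. Then there are $c>0$ and a measurable set $\mathcal B\subset[1,\infty)$ with
\[
\int_{\mathcal B}\frac{dv}v<\infty
\]
such that the following hold for every $v\in[1,\infty)\setminus\mathcal B$.
\begin{enumerate}
\item[(i)] There is an isoperimetric region of volume $v$, and it is unique up to null sets and translations of $\rr^k$.
\item[(ii)] Let $\Sg$ be the regular part of its boundary. If $\varphi\in C_c^\infty(\Sg)$ satisfies $\int_\Sg\varphi=0$ and $\int_\Sg\varphi x_j=0$ for $1\le j\le k$, then
\[
Q(\varphi)\ge c\,v^{-(n+2)/(n+1)}\Big(\int_\Sg|\varphi|\Big)^2.
\]
\end{enumerate}
In particular, if $k=0$ and $n+1\le7$, the boundary is a smooth hypersurface of constant mean curvature that is strictly stable under volume preserving variations.
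\end{theorem}

\begin{proof}
Existence for large $v$ is fact (c) of Section~\ref{sec:prelim}. We claim that, for some $\eps_0>0$, uniqueness and (ii) with $c=\eps_0$ hold whenever $v\ge1/\eps_0$ and $\eps(v)\le\eps_0$. Otherwise there are volumes $v_i\to\infty$ with $\eps(v_i)\to0$ at which uniqueness fails, or at which (ii) fails with $c=1/i$. After rescaling, translating and passing to a subsequence, the first alternative contradicts Proposition~\ref{prp:unique} and the second contradicts Proposition~\ref{prp:stab}. By Lemma~\ref{lem:good}, the remaining volumes $v\ge1$ form a set of finite measure for $dv/v$.

If $k=0$ and $n+1\le7$, then $\Sg$ is compact. The infimum of $Q$ over the functions with mean zero and unit $L^2$ norm is attained by a smooth function, and it is positive by (ii).
\end{proof}

The set $\mathcal B$ has density zero at infinity, since the length of $\mathcal B\cap(v,2v)$ is at most $2v\int_{\mathcal B\cap(v,\infty)}dx/x$. The case $n+1=3$, $k=0$ therefore answers \cite[Open Question~1.4]{aps}. The case $n+1=2$ of the next result is \cite[Conj.~1.3]{aps}.

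\begin{corollary}
The conclusions of Theorem~\ref{thm:main} hold in every complete manifold of dimension at least two with nonnegative sectional curvature and Euclidean volume growth, $\rr^k$ being its maximal Euclidean factor.
\end{corollary}

\begin{proof}
Under nonnegative sectional curvature, the asymptotic cone contains a line only if the manifold does \cite[Thm.~4.6]{abfp}. So \eqref{H} holds.
\end{proof}

\begin{remark}
The set $\mathcal B$ cannot in general be taken bounded, by \cite[Thm.~1.2]{aps}. Nor can \eqref{H} simply be omitted. An example of Kasue and Washio, discussed in the introduction of \cite{abfp}, has $\Ric\ge0$ and Euclidean volume growth, contains no line, and has isoperimetric regions of all volumes. It carries a one-parameter group of isometries with unbounded orbits, so none of these regions is unique.
\end{remark}

\end{document}
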